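\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\out}{\mathrm{outflow}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\Ot}{\widetilde O}

\begin{document}

\title{Multiple-source multiple-sink maximum flow in directed planar
graphs in $O(n(\log\log n)^3)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a maximum flow in a directed planar graph with polynomially
bounded integer capacities, and with any number of sources and sinks, can
be found in $O(n(\log\log n)^3)$ expected time, or deterministically in
$o(n\log n)$ time. The best published bound for the problem is
$O(n\log^3 n/(\log\log n)^2)$. Our bounds also hold for planar shortest
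paths with negative lengths.
\end{abstract}

\section{Introduction}

Planar maximum flow has long been harder with many terminals than with
two. For one source and one sink, Borradaile and Klein~\cite{BK} gave an
$O(n\log n)$ algorithm for directed graphs, and Italiano, Nussbaum,
Sankowski and Wulff-Nilsen~\cite{INSW} gave an $O(n\log\log n)$ algorithm
for undirected graphs. Whether directed graphs allow a similar improvement
was asked in~\cite{WN}.

Several sources cannot be merged into one without destroying planarity.
Miller and Naor~\cite{MN} therefore posed the version with many sources
and sinks as a separate problem. It is the version that arises in image
segmentation, where every pixel may be a terminal. Klein and
Mozes~\cite{KM} solved the case of one sink in $O(n^{1.5}\log n)$ time.
Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen~\cite{BKMNW} solved
the general case in $O(n\log^3n)$ time, and Gawrychowski and
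Karczmarz~\cite{GK} saved a further factor of $(\log\log n)^2$. These
algorithms spend at least linear time on each of $\Theta(\log n)$ levels
of separators, so speeding up the individual levels cannot bring them
below $n\log n$.

\paragraph{New result}
Throughout, capacities and supplies are integers of absolute value at most
$U$, and arithmetic on $O(\log(nU))$-bit integers takes constant time.

\begin{theorem}\label{thm:main}
A multiple-source multiple-sink maximum flow in an $n$-node directed
planar graph can be computed
\begin{enumerate}
\item[(i)] in $O(n(\log\log(nU))^3)$ expected time, and
\item[(ii)] if $U=n^{O(1)}$, deterministically in $O(n\log^{\gamma}n)$
time, for an absolute constant $\gamma<1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:sssp}
Given a directed planar graph with integer lengths in $[-U,U]$, one can
compute single-source distances, or decide that there is a negative cycle,
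within the same bounds.
\end{corollary}

The previous bounds for shortest paths are $O(n\log(nU))$~\cite{Kar} and,
for real lengths without negative cycles, $O(n\log n)$~\cite{TD}. Unlike
the algorithms of~\cite{KM,BKMNW}, ours is not strongly polynomial.

As in~\cite{INSW}, we divide the graph into pieces of polylogarithmic size
and then work in time nearly linear in the number of boundary nodes. For
shortest paths this is made possible by the method of Fakcharoenphol and
Rao~\cite{FR}, which Karczmarz~\cite{Kar} combined with scaling. Our main
tool, Theorem~\ref{thm:sparse}, plays the same role for flows. Given only
the net flow at the $k$ boundary nodes of a preprocessed piece, it builds
a nonplanar network of size nearly linear in $k$ that approximates the
\emph{residual} piece within a polylogarithmic factor. It does so without
reading the piece again. Repeated augmentation in such networks leads to
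an exact answer.

These networks are vertex sparsifiers in the sense of Moitra~\cite{Moi},
with extra nodes allowed. Subramanian~\cite{Sub} found near-linear
substitutes that preserve reachability among the boundary nodes. For
undirected graphs with all terminals on one face, Goranci, Henzinger and
Peng~\cite{GHP} gave exact cut sparsifiers of size $O(k^2)$. Since a piece
has $O(k^2)$ nodes to begin with, quadratic size would gain nothing here.
Our use of pseudoflows follows~\cite{Hoc,BKMNW}.

\subsection{Organization}
Section~\ref{sec:prel} fixes notation and states the results we use.
Section~\ref{sec:algo} presents and analyzes the algorithm, assuming
Theorem~\ref{thm:sparse}, which is proved in Section~\ref{sec:sparse}.
Section~\ref{sec:convert} turns the resulting pseudoflow into a flow.

\section{Preliminaries}\label{sec:prel}

The notation $\Ot$ hides a fixed power of $\log(nU)$. We write $(a,a']$
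for $\{a+1,\dots,a'\}$.

\subsection{Flow}
Each edge has two opposite darts $d$ and $\rev(d)$, with nonnegative
integer capacities. A \emph{pseudoflow} is a function $f$ on darts with
$f(\rev(d))=-f(d)$ and $f(d)\le c(d)$. Its residual capacities are
$c_f=c-f$, and $\out_f(z)$ is the sum of $f$ over the darts leaving the
node $z$. For a node set $X$, let $c(X)$ be the total capacity of the
darts leaving $X$. Then $c_f(X)=c(X)-\out_f(X)$, and both $c$ and $c_f$
are submodular:
\[ c(X\cap Y)+c(X\cup Y)\le c(X)+c(Y). \]

Each node has a \emph{supply} $\sigma(z)$, positive at sources and
negative at sinks. An unlimited source or sink is modeled by supply
$\pm nU$. A \emph{flow} is a pseudoflow in which every $\out_f(z)$ lies
between $0$ and $\sigma(z)$. Its value is the total outflow of the
sources.

The \emph{imbalance} of $z$ under a pseudoflow is $\sigma(z)-\out_f(z)$.
It is an \emph{excess} if positive and a \emph{deficit} if negative. A
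pseudoflow is \emph{maximum} if no residual path leads from an excess to a
deficit.

\subsection{Embedded Planar Graphs}
A dual dart has length equal to the capacity of its primal dart. In a
connected graph, we call a nonempty proper node set $X$ a \emph{bond} if
$X$ and its complement both induce connected subgraphs. The darts leaving
a bond form a simple dual cycle. The circulations of a plane graph are
exactly the differences of potentials on its faces.

We use the following deterministic algorithms for plane graphs of size
$N$.
\begin{itemize}
\item Integral maximum flow in $O(N\log N)$ time for one source and one
sink~\cite{BK}, and in $O(N\log^3N)$ time in general~\cite{BKMNW}.
\item Shortest paths with nonnegative lengths in $O(N)$ time~\cite{HKRS}.
\item Distances between nodes of one face in $O(\log N)$ time each, after
$O(N\log N)$ preprocessing~\cite{Kle}.
\item Erickson's parametric form~\cite{Eri} of~\cite{BK}. It raises the
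value of an $st$-flow from zero to the maximum while maintaining a
shortest-path tree of the residual dual, rooted at a face incident to $t$.
With ties broken as in those papers, the tree changes $O(N)$ times, each
time by the exchange of one dart. The total time is $O(N\log N)$.
\end{itemize}

A matrix $M$ is \emph{Monge} if $M(a,b)+M(a',b')\le M(a',b)+M(a,b')$
whenever $a\le a'$ and $b\le b'$. Given access to the entries of a
$k\times k$ Monge matrix, one can find the minimum of any contiguous
submatrix in $\log^{O(1)}k$ time after $k\log^{O(1)}k$
preprocessing~\cite{KMNS}. This also holds for partial Monge matrices, in
which the defined entries of each row and each column are consecutive.

\subsection{Separators}
A \emph{piece} of a triangulated plane graph is a connected subgraph
formed from a set of its faces. The other faces of the piece are its
\emph{holes}. Nodes on holes are \emph{boundary nodes}, and the other
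nodes are \emph{interior}. An \emph{$r$-division} partitions the faces
into $O(n/r)$ pieces, each with $O(r)$ nodes, $O(\sqrt r)$ boundary nodes
and $O(1)$ holes.

\begin{theorem}[Klein, Mozes and Sommer~\cite{KMS}]\label{thm:kms}
In linear time one can compute a binary tree of pieces, of depth
$O(\log n)$, whose root is the whole graph. The two children of a piece
$P$ partition its faces and share $O(\sqrt{|P|})$ nodes. For every $r$
above a constant, the tree contains an $r$-division, which can be listed
in linear time.
\end{theorem}

We also need to solve nonplanar instances, with $m$ edges and integer
capacities at most $W$. For some constant $\gamma<1$ this takes
\begin{equation}\label{eq:general}
m\,2^{O(\log^\gamma m)}\log W
\end{equation}
time deterministically, by~\cite{Det,CKLMP} and capacity scaling.

A second solver uses separators. A \emph{separator tree} of a graph is a
binary tree of depth $O(\log m)$ whose leaves partition the edges into
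sets of constant size. The \emph{weight} of a tree node is one plus the
number of graph nodes incident both to an edge below it and to an edge not
below it.

\begin{theorem}[Dong et al.~\cite{Dong}]\label{thm:ipm}
Suppose we are given a separator tree in which, for every $K$, the nodes
on any $K$ root-to-leaf paths and their children have total weight at most
$B\sqrt K$. Then an integral maximum flow can be found in
$(m+B\sqrt m)\log^{O(1)}(mW)$ expected time.
\end{theorem}

The main theorem of~\cite{Dong} is the planar case, where $B$ is about
$\sqrt m$. The form above is what its proof gives. As explained
in~\cite[Section~9]{Dong}, and used again in~\cite{DY}, the graph enters
the analysis only through this bound on paths. Up to logarithmic factors,
the algorithm takes $\sqrt m$ steps, of which a $2^{-\ell}$ fraction
update $4^\ell$ paths at cost $B2^\ell$. Part~(ii) of
Theorem~\ref{thm:main} does not use Theorem~\ref{thm:ipm}.

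\section{The Algorithm}\label{sec:algo}

\begin{definition}
A \emph{cell} is a connected plane network with one or two distinguished
faces, its \emph{holes}, bounded by disjoint simple cycles. The nodes of
these cycles are its \emph{terminals}. A vector $x$ on the terminals is
\emph{routable} in a network if some pseudoflow has outflow $x$ at the
terminals and zero elsewhere.
\end{definition}

\begin{theorem}\label{thm:sparse}
Consider a cell with $N$ edges, $k$ terminals and total capacity at most
$W$. There is an $\alpha=\log^{O(1)}(NW)$ for which the following holds.
After $O(N\log N)$ preprocessing, given any routable integer vector $x$,
one can build in $k\log^{O(1)}(NW)$ time a network $H_x$ that contains the
terminals, has integer capacities, and satisfies:
\begin{enumerate}
\item[(a)] if $x+y$ is routable in the cell, then $y$ is routable in
$H_x$;
\item[(b)] if $y$ is routable in $H_x$, then $x+y/\alpha$ is routable in
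the cell.
\end{enumerate}
The preprocessing and the construction are deterministic.
\end{theorem}

A piece may have more than two holes, so we cut it further. Whenever an
edge belongs to two subgraphs, we give its capacities to one of them and
zero capacities to the other.

\begin{lemma}\label{lem:split}
In $O(r)$ time, a piece of an $r$-division can be split into $O(\sqrt r)$
\emph{explicit} edges and a collection of connected subgraphs, with the
following property. Call a node \emph{explicit} if it is a boundary node,
an end of an explicit edge, or in two of the subgraphs. Then the explicit
nodes of each subgraph lie on at most two of its faces, and their number,
summed over the subgraphs, is $O(\sqrt r)$.
\end{lemma}

\begin{proof}
Let $\rho=\lceil\sqrt r\rceil$. Define the level of a face of the piece as
its distance from a fixed hole in the unweighted dual. Choose a residue
class modulo $\rho$ such that only $O(\sqrt r)$ edges separate a level $i$
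in the class from level $i+1$.

For each $i\ge0$ in the class, consider the dual components formed by the
faces of level greater than $i$, and keep those that contain a hole. Such
a component and its complement are both connected in the dual, so a simple
cycle separates them. The kept components form a laminar family, and their
cycles have total length $O(\sqrt r)$. Cut the piece along these cycles,
giving each cycle to both sides. We obtain connected regions, and each
cycle bounds a new hole in two of them.

The regions form a rooted tree, and each leaf region contains an original
hole. Hence the regions with more than two holes have only $O(1)$ holes
altogether. In such a region, a dual path of decreasing levels joins each
hole to the outer hole and crosses at most $\rho+1$ edges. (The outer hole
of the root region is the fixed hole.) Make the crossed edges explicit and
remove them. This merges all holes of the region into one face. The
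required subgraphs are the components of the regions.
\end{proof}

We turn a copy of each subgraph into a cell as follows. For each explicit
node $z$, place a new terminal in a hole containing $z$. Join it to $z$ by
an edge whose capacities exceed the total capacity of the subgraph. This
terminal represents $z$. Then join the terminals in each hole by a cycle
of zero capacity, adding dummy terminals if there are fewer than three.

The algorithm has a parameter $r\le n$. Let $\Gamma=(nU)^2$, and let
$\alpha=\Ot(1)$ be an integer for which Theorem~\ref{thm:sparse} holds in
all cells. We may assume that $n$ exceeds a large constant.

\begin{algorithm}[h]
\caption{MaxFlow(graph $G$, supplies $\sigma$, parameter $r$)}
\label{alg}
\begin{algorithmic}[1]
\STATE triangulate $G$ using edges of capacity zero, find an $r$-division,
and set $f:=0$
\FOR{each piece $P$}
\STATE add to $f$ three successive maximum flows in the residual graph of
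$P$: from interior excesses to interior deficits, from interior excesses
to the boundary, and from the boundary to interior deficits\label{local}
\ENDFOR
\STATE let $G'$ be the residual graph, with supply equal to the imbalance
at boundary nodes and zero elsewhere
\STATE multiply the capacities and supplies of $G'$ by $\Gamma$
\STATE split the pieces of $G'$ into cells, preprocess each cell $C$, and
set $x_C:=0$
\FOR{$\Theta(\alpha\log(nU))$ rounds}\label{loop}
\STATE let $H$ consist of the residual explicit edges and the networks
$H_{x_C}$
\STATE divide the capacities of $H$ by $\alpha$ and round them down
\STATE find an integral maximum flow $h$ in $H$\label{solve}
\STATE add $h$ to the flow on the explicit edges
\STATE for each $C$, add to $x_C$ the outflows of the restriction of $h$
to $H_{x_C}$
\ENDFOR
\STATE route $x_C$ in each cell $C$, obtaining a flow $g$ in
$G'$\label{recover}
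\STATE round $g/\Gamma$ to an integral flow of no smaller value, and add
it to $f$\label{round}
\STATE convert the pseudoflow $f$ into a flow\label{convert}
\end{algorithmic}
\end{algorithm}

In the second and third flows of Line~\ref{local}, the boundary nodes are
unlimited sinks and unlimited sources, respectively. In the main loop, the
supplies of $G'$ are represented by explicit edges from a super-source and
to a super-sink. In $H$, each terminal is identified with the explicit
node it represents. The network $H$ has $m=\Ot(n/\sqrt r)$ edges.

\subsection{Correctness of Algorithm~\ref{alg}}

\begin{lemma}\label{lem:loop}
Throughout the loop in Line~\ref{loop}, the vectors $x_C$ and the flows on
the explicit edges extend to a flow in $G'$. When the loop ends, the value
of this flow is less than $\Gamma$ below the maximum.
\end{lemma}

\begin{proof}
If $y$ is added to $x_C$, then $\alpha y$ is routable in $H_{x_C}$. So
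$x_C+y$ is routable in $C$ by Theorem~\ref{thm:sparse}(b). Conservation at
explicit nodes and the capacities of explicit edges are respected because
$h$ is a flow. This proves the first claim.

Suppose the current value is $\nu$ below the maximum. The difference
between a maximum flow and the current one induces in each cell a vector
$y$ with $x_C+y$ routable. By Theorem~\ref{thm:sparse}(a), $H$ has a flow
of value $\nu$ before its capacities are divided. Afterwards every cut has
capacity at least $\nu/\alpha-m$, so $h$ has at least that value. Thus
$\nu$ shrinks by a factor $1-1/(2\alpha)$ in each round as long as
$\nu\ge2\alpha m$. Initially $\nu\le(nU)^{O(1)}$, and $2\alpha m<\Gamma$.
\end{proof}

\begin{lemma}\label{lem:pseudo}
After Line~\ref{round}, $f$ is a maximum pseudoflow.
\end{lemma}

\begin{proof}
Call a node set \emph{closed} if no residual dart leaves it. If we add a
residual pseudoflow whose total outflow from a closed set is nonnegative,
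then it is zero on all darts leaving the set, and the set remains closed.

Consider Line~\ref{local} for a piece $P$. After the first flow, the set
reachable in $P$ from the interior excesses is closed and contains no
interior deficit. It stays closed during the second flow. Let $A$ be the
set then reachable from the remaining interior excesses. It contains no
interior deficit and no boundary node. Hence it is closed in $G$. All
later flows have zero outflow on $A$, so it stays closed.

After the third flow, let $A'$ be the set of nodes that can reach an
interior deficit within $P$. It contains no boundary node, so its
complement in $G$ is closed and stays closed.

It follows that a residual path from an excess to a deficit must begin and
end at boundary nodes. By Lemma~\ref{lem:loop} and integrality, the flow
added in Line~\ref{round} is a maximum flow of the unscaled $G'$. So there
is no such path.
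\end{proof}

Lemma~\ref{lem:convert} below shows that Line~\ref{convert} produces a
maximum flow, which completes the proof of correctness.

\subsection{Running Time of Algorithm~\ref{alg}}

\begin{lemma}\label{lem:finish}
Lines~\ref{recover} and~\ref{round} take $O(n\log r)+\Ot(n/\sqrt r)$ time.
\end{lemma}

\begin{proof}
Consider a cell with two holes and a routable vector $x$. Merge the
terminals of each hole into one node. Using one planar $st$-flow of
prescribed value, send between the holes the net amount that $x$ requires.
The rest of $x$ is routable in the residual network and sums to zero on
each hole.

Replace the dual node of each hole by one leaf for each edge of the hole.
We call these leaves \emph{gaps}. A routing of the rest of $x$ is the
difference of a potential on the faces and gaps. The potential must respect
the residual dual lengths and have prescribed differences between
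consecutive gaps. It is therefore determined on the gaps of each hole up
to an additive constant.

Fix the constant on the first hole. The feasible constants on the second
hole form a nonempty interval. Its upper end is determined by the
distances from the first hole, so one shortest-path computation finds it.
A second computation, started from all gaps with their potentials, extends
the potential to the faces. For a cell with one hole, only this last
computation is needed. Over all cells the time is $O(n\log r)$.

To round, we repeatedly push flow around a cycle of fractional edges until
one of them becomes integral. We include an edge from the super-sink to
the super-source and never decrease its flow. With dynamic trees this
takes logarithmic time per edge~\cite{KP}. We first do it inside each
piece, in $O(r\log r)$ time.

The fractional edges left in a piece form a forest. By conservation, its
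leaves are boundary nodes. The forest thus consists of $O(\sqrt r)$ paths
whose inner nodes are interior and have degree two in the forest. The
flows along one such path are congruent modulo $1$, so the path can be
treated as a single edge. We finish on the resulting graph of
$O(n/\sqrt r)$ edges.
\end{proof}

The networks $H$ are built in $\Ot(n/\sqrt r)$ total time, and
Line~\ref{convert} takes linear time. The cost of the algorithm therefore
consists of
\begin{itemize}
\item $O(n\log r)+\Ot(n/\sqrt r)$ time,
\item $O(n/r)$ planar instances in Line~\ref{local}, each with $O(r)$
nodes and numbers of size $O(rU)$, and
\item $\Ot(1)$ executions of Line~\ref{solve}.
\end{itemize}

\begin{lemma}\label{lem:tree}
Line~\ref{solve} can be executed in $\Ot(n/r^{1/4})$ expected time.
\end{lemma}

\begin{proof}
Each piece of the $r$-division accounts for at most $s=\Ot(\sqrt r)$ edges
of $H$. Here we assign each supply edge to a piece containing its end. Pad
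with dummy edges so that each piece has exactly $s$. Take the tree of
Theorem~\ref{thm:kms} down to the $r$-division, and continue below each
piece by halving its edges arbitrarily. This is a separator tree of $H$.
Fix $K$ root-to-leaf paths.

At each depth below the $r$-division, the relevant nodes have total weight
\[ O(\min\{Ks,\;ns/r\})=O\bigl(s\sqrt{Kn/r}\bigr)=\Ot(\sqrt{nK}). \]

Every other tree node is a piece, and its weight exceeds its number of
boundary nodes by at most three. Consider an $r'$-division in the tree of
Theorem~\ref{thm:kms}, with $r'=\Theta(1+n/K)$. A boundary node of a piece
at or above this division is a boundary node of one of its descendants in
the division. So at each depth these pieces contribute
$O(n/\sqrt{r'})=O(\sqrt{nK})$. A piece below this division has
$O(\sqrt{r'}\log n)$ boundary nodes, and only $O(\min\{K,n\}\log n)$ such
pieces are relevant.

Theorem~\ref{thm:ipm} therefore applies with $B=\Ot(\sqrt n)$. It gives
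time $\Ot(m+\sqrt{nm})=\Ot(n/r^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c_0$ be a large constant.

(i) Set $r=\log^{c_0}(nU)$. If $r\ge n$, the algorithm of~\cite{BKMNW}
already meets the bound. Otherwise run Algorithm~\ref{alg},
using~\cite{BKMNW} in Line~\ref{local}. The time is
$O(n\log^3r)+\Ot(n/r^{1/4})$, and the second term is $O(n)$.

(ii) Set $r_0=n$ and $r_{j+1}=2^{c_0\log^\gamma r_j}\log^{c_0}n$. On an
instance of size $O(r_j)$, run Algorithm~\ref{alg} with parameter
$r_{j+1}$. Use~\eqref{eq:general} in Line~\ref{solve} and recursion in
Line~\ref{local}. The work outside the recursive calls is
$O(r_j\log r_{j+1})$. Stop at a constant depth $d$ with
$3\gamma^d\le\gamma$, and use~\cite{BKMNW} there. At each depth the
instances have total size $O(n)$, and their numbers are at most
$n^{O(1)}$. Since $\log r_j=O(\log^{\gamma^j}n)$, the total time is
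$O(n\log r_1+n\log^3r_d)=O(n\log^\gamma n)$.
\end{proof}

The cube in part~(i) comes only from Line~\ref{local}. All other steps
take $O(n\log\log(nU))$ expected time.

\begin{proof}[Proof of Corollary~\ref{cor:sssp}]
We use the duality of~\cite{MN} in each connected component. Give each
missing reverse dart length $2nU$. If two opposite darts have negative
total length, report a negative cycle. Otherwise regard the lengths as
possibly negative capacities in the dual graph, and choose any integral
antisymmetric $f$ that respects them. One maximum flow in the residual
graph, with supplies $-\out_f$, decides whether some circulation respects
the capacities, and finds one if so. Such a circulation is a potential on
the original nodes that makes all reduced lengths nonnegative. It exists
exactly when there is no negative cycle. Now apply~\cite{HKRS}.
\end{proof}

\section{Sparsifying a cell}\label{sec:sparse}

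We now prove Theorem~\ref{thm:sparse}. In this section $\Ot$ hides powers
of $\log(NW)$. Fix a pseudoflow $f$ that routes $x$. It is used only in
the analysis. For a set $I$ of terminals, let $\kappa(I)$ be the minimum
of $c(X)$ over the node sets whose terminals are exactly $I$. The
corresponding minimum of $c_f(X)$ is $\kappa_x(I)=\kappa(I)-x(I)$. Cyclic
intervals of a hole may be empty or full.

\begin{lemma}\label{lem:bond}
Let $y$ sum to zero. Then $x+y$ is routable if and only if
$y(X)\le c_f(X)$ for every bond $X$. A bond meets each hole in a cyclic
interval.
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, routability is equivalent to the
inequality for all node sets. The function $c_f(X)-y(X)$ is additive over
the components of $X$. It is likewise additive over the complements of the
components of the complement of $X$. Applying these two facts in turn to a
violated set gives a violated bond. The dual cycle of a bond visits each
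hole at most once, which gives the last claim.
\end{proof}

A residual flow between terminals decomposes into paths. We sort the paths
into classes, and record each class as a load on a grid whose rows are
origins and whose columns are destinations. Cuts give upper bounds on the
loads of certain boxes in the grid. We first show that a small network can
approximately enforce all these bounds at once.

\subsection{Priced Grids}

A \emph{box} in the grid $(0,p]\times(0,q]$ is a product of two intervals.

\begin{definition}
A \emph{priced grid} assigns nonnegative integer prices to four families
of boxes:
\[
\begin{array}{lll}
\text{quadrants:} & (0,a]\times(b,q]\ \text{ at price } u(a,b), &
(a,p]\times(0,b]\ \text{ at price } v(a,b),\\[2pt]
\text{strips:} & A\times(0,q]\ \text{ at price } S(A), &
(0,p]\times B\ \text{ at price } T(B).
\end{array}
\]
Here $0\le a\le p$, $0\le b\le q$, and $A$ and $B$ are intervals. We
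require:
\begin{enumerate}
\item[(P1)] $S$ and $T$ are monotone under inclusion.
\item[(P2)] $u$ and $v$ are Monge.
\item[(P3)] If a nonempty box $(a,a']\times(b,b']$ lies in a priced box of
price $\omega$, then
\begin{align*}
u(a',b)&\le12\,\bigl(u(a,b)+u(a',b')+\omega\bigr),\\
v(a,b')&\le12\,\bigl(v(a,b)+v(a',b')+\omega\bigr).
\end{align*}
\end{enumerate}
A \emph{load} is a nonnegative function on the grid. It is
\emph{$\beta$-light} if its sum over each priced box is at most $\beta$
times the price.
\end{definition}

\begin{lemma}\label{lem:gadget}
For a priced grid with $p,q=O(N)$ and prices $O(W)$, there is an acyclic
network, its \emph{gadget}, with an input for each row and an output for
each column, such that:
\begin{enumerate}
\item[(a)] every $1$-light load can be routed, with the load of $(i,j)$
going from input $i$ to output $j$;
\item[(b)] every path decomposition of a flow from the inputs to the
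outputs gives an $\Ot(1)$-light load.
\end{enumerate}
The gadget can be built in $\Ot(p+q)$ time if values of $S$ and $T$, and
submatrix minima of $u$ and $v$, are available in $\Ot(1)$ time.
\end{lemma}

\begin{proof}
\emph{Staircases.} Let $\delta$ range over $\frac12,1,2,4,\dots$ until it
exceeds all prices. We cover the quadrants of price less than $\delta$ by
a coarse staircase, in the manner of a shallow cutting~\cite{Mat}.

Put $a_0=0$. For $t=1,2,\dots$, among the pairs $(a,b)$ with $a>a_{t-1}$
and $u(a,b)<\delta$, let $(e_t,b_t)$ be one with $b$ minimum. Stop if
there is no such pair. Let $a_t$ be the largest $a$ such that
$u(a,b)<2\delta$ for some $b\le b_t$. These numbers are found by binary
search. By the maximality of $a_t$,
\[
a_{t-1}<e_t\le a_t,\qquad b_t<b_{t+1},\qquad u(e_{t+1},b_t)\ge2\delta .
\]
Call $(0,a_t]\times(b_t,q]$ a \emph{step}, and $(a_t,b_t)$ its
\emph{corner}. Each step lies in a quadrant of price less than $2\delta$.
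Each $u$-quadrant of price less than $\delta$, if nonempty, lies in a
step.

Reversing both coordinates exchanges the roles of $u$ and $v$, and gives a
second staircase of level $\delta$. Let $D_\delta$ be the union of the
steps of both. We argue for $u$ below; the case of $v$ is symmetric.

The \emph{closure} of $(a,a']\times(b,b']$ is $[a,a']\times[b,b']$. We
claim:
\begin{quote}
$(*)$ The closure of a priced box of price $\omega$ contains
$O(1+\omega/\delta)$ corners of level $\delta$.
\end{quote}
The corners in the closure have consecutive indices, say $i-1,i,\dots,j$,
and we may assume $i<j$. Then $(e_i,e_j]\times(b_i,b_j]$ lies in the box.
For $i\le t<j$, (P2) gives
\[ u(e_{t+1},b_i)-u(e_t,b_i)\ge u(e_{t+1},b_t)-u(e_t,b_t)>\delta. \]
Summing over $t$ and applying (P3), we get
$(j-i)\delta\le u(e_j,b_i)\le12(2\delta+\omega)$. This proves $(*)$.

\emph{Blocks.} We partition each staircase recursively. For a range
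$[i,j]$ of corner indices with median $t$, create the \emph{block}
$(a_{i-1},a_t]\times(b_t,b_{j+1}]$, where $b_{j+1}=q$ if $j$ is the last
index. Then recurse on $[i,t-1]$ and $[t+1,j]$. The block lies in step $t$
and has corner $t$ in its closure.

The blocks created at one depth of the recursion form a \emph{chain}.
Their row intervals are disjoint and increasing, and so are their column
intervals. Hence, if a box meets several blocks of a chain, it contains
all of them but the first and the last. By $(*)$, a priced box of price
$\omega$ meets $O(1+\omega/\delta)$ blocks of any chain of level $\delta$.
There are $\Ot(1)$ chains in all.

\emph{Tiles.} Let $Q$ be a block of level $2\delta$. It lies in a quadrant
of price less than $4\delta$. By $(*)$, its closure contains $O(1)$
corners of level $\delta$. A step whose corner is outside the closure
meets $Q$, if at all, in a prefix or suffix of the rows of $Q$ or of its
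columns. Therefore $Q\setminus D_\delta$ is a disjoint union of $O(1)$
boxes, which binary search finds. Call them \emph{tiles} of level
$\delta$.

\emph{The network.} For each tile $A\times B$ of level $\delta$, build a
balanced binary in-tree on the inputs $A$. The arc leaving a tree node
that spans $A'$ has capacity $S(A')$. In the same way, using $T$, build an
out-tree on the outputs $B$. Join the two roots by an arc of capacity
$\min\{4\delta,S(A),T(B)\}$. The tiles of one chain need $O(p+q)$ arcs.
This gives the time bound.

\emph{Proof of (a).} The set $D_{1/2}$ is covered by quadrants of price
zero, and the last $D_\delta$ is the whole grid. So a pair with positive
load lies in some $D_{2\delta}\setminus D_\delta$, and hence in a tile.
Route its load through that tile. The bounds on strips show that the
capacities given by $S$ and $T$ are respected. The tile lies in a quadrant
of price less than $4\delta$, so the capacity $4\delta$ is respected too.

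\emph{Proof of (b).} Fix a priced box of price $\omega$ and one chain,
whose tiles have level $\delta$. If $\delta\le\omega$, the box meets
$O(\omega/\delta)$ of these tiles, and together they carry $O(\omega)$.

Now let $\delta>\omega$. If the box is a quadrant, it lies in $D_\delta$
and meets none of the tiles. If it is a strip, it meets $O(1)$ of them. In
each one, the rows (or columns) of the strip are spanned by $O(\log N)$
tree nodes. By (P1), each of these nodes passes at most $\omega$. Summing
over the chains proves (b).
\end{proof}

\subsection{Paths with Both Ends on One Hole}

Fix a hole with terminal set $K$. For $I\subseteq K$ let
\[ \varphi(I)=\min\{c_f(X): X\cap K=I\}. \]
This function is submodular. Build a balanced binary tree whose leaves are
the terminals of $K$ in order. For each internal tree node, and each of
the two orderings $(L,R)$ of the terminal sets of its children, we define
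a grid.

Number $L=\{s_1,\dots,s_p\}$ and $R=\{t_1,\dots,t_q\}$ away from the place
where the two intervals meet. Row $i$ stands for $s_i$ and column $j$ for
$t_j$. Let $I_{ab}=\{s_1,\dots,s_a,t_1,\dots,t_b\}$, and set
\[ u(a,b)=\varphi(I_{ab}),\qquad v(a,b)=\varphi(K\setminus I_{ab}). \]
Let $S(A)$ be the minimum of $\varphi$ over the cyclic intervals that
contain the terminals of $A$ and avoid $R$. Let $T(B)$ be its minimum over
those that contain $L$ and avoid the terminals of $B$.

A pair $(i,j)$ \emph{leaves} a node set $X$ if the terminal of row $i$ is
in $X$ and the terminal of column $j$ is not.

\begin{lemma}\label{lem:one}
These are priced grids. Any residual flow along paths from $L$ to $R$
gives a $1$-light load. For a bond $X$, only $O(\log k)$ of the grids
contain pairs that leave $X$. In each of them, these pairs lie in one box
of price at most $c_f(X)$.
\end{lemma}

\begin{proof}
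For a priced box of price $\omega$ there is a set $Z$ with $c_f(Z)=\omega$
that all its pairs leave. This proves the claim about loads. (P1) is
immediate, and (P2) follows from submodularity.

For (P3), let $Y$ and $Y'$ attain $u(a,b)$ and $u(a',b')$. The set
$(Z\cap Y')\cup Y$ meets $K$ in $I_{a'b}$. Hence
\begin{equation}\label{eq:uncross}
u(a',b)\le c_f\bigl((Z\cap Y')\cup Y\bigr)\le\omega+u(a',b')+u(a,b).
\end{equation}
If instead $Y$ and $Y'$ attain $v(a,b)$ and $v(a',b')$, the set
$(Z\cap Y)\cup Y'$ bounds $v(a,b')$ in the same way.

A bond $X$ meets $K$ in a cyclic interval $I$ with $\varphi(I)\le c_f(X)$.
This interval splits $L\cup R$ for at most two tree nodes of each depth.
Suppose some pair of a grid leaves $X$. If $I$ avoids $R$ or contains $L$,
the leaving pairs form a strip of price at most $\varphi(I)$. Otherwise
$I$ has one end inside $L$ and one inside $R$. Then $I$ is some $I_{ab}$
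or its complement, and the leaving pairs form the corresponding quadrant.
\end{proof}

\subsection{Paths Between Two Holes}\label{sec:two}

Now let $L$ and $R$ be the terminal sets of the two holes, of sizes $p$
and $q$. We treat paths from $L$ to $R$. For the other direction the whole
construction is repeated with the holes exchanged. The new difficulty is
that paths and cuts can wind around the holes many times.

The cell lies in an annulus. Lift it to the universal cover, an infinite
strip, and let $\tau$ be the translation by one turn. Number the lifted
terminals $s_i$ and $t_j$ along the strip, so that $\tau s_i=s_{i+p}$ and
$\tau t_j=t_{j+q}$.

A \emph{left set of type $(a,b)$} is a set of lifted nodes that contains
$s_i$ exactly for $i\le a$, and $t_j$ exactly for $j\le b$. It must also
contain all nodes far enough to the left and none far enough to the right.
Its complement is a \emph{right set of type $(a,b)$}. Let $\Lambda(a,b)$
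and $\Lambda'(a,b)$ be the minimum capacities of a left set and of a right
set of this type. Both matrices are Monge, by submodularity. Both are
invariant under $(a,b)\mapsto(a+p,b+q)$.

Call a left set \emph{regular} if it contains an initial segment of the
lifts of each node. Any left set can be made regular by exchanging, for
each node, finitely many of its lifts for equally many others. This
preserves the type, and it does not increase the number of lifts of any
dart that leave the set. So the minima are attained by regular sets.

Let $\Delta(a,b)=\Lambda(a,b+q)-\Lambda(a,b)=\Lambda(a-p,b)-\Lambda(a,b)$.
By the Monge property, $\Delta$ is nonincreasing in $a$ and nondecreasing
in $b$. Hence, for $0\le a\le2p$, $0\le b\le2q$ and any integer $w$,
\begin{equation}\label{eq:sandwich}
\Delta(0,(w-2)q)\le\Delta(a,b+wq)\le\Delta(0,(w+2)q).
\end{equation}
The same holds for $\Lambda'$. The function
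$w\mapsto\Lambda(0,wq)+\Lambda'(0,wq)$ is convex and takes nonnegative
integer values. Shift the numbering of the $t_j$ by a multiple of $q$ so
that \emph{this function is minimized at $w=0$}. This choice does not
depend on $x$.

Two left sets differ in finitely many nodes. So the net amount of the
lifted $f$ leaving a left set of type $(a,b)$ is $\theta+\xi(a,b)$. Here
$\theta$ is a constant, and $\xi(a,b)$ is the signed sum of $x$ over
$s_1,\dots,s_a$ and $t_1,\dots,t_b$. The minimum residual capacities of
left and right sets are therefore
\[ u_0=\Lambda-\theta-\xi,\qquad v_0=\Lambda'+\theta+\xi . \]
These matrices are nonnegative, Monge, and invariant under translation by
$(p,q)$.

The next lemma shows that only a constant number of windings matter.

\begin{lemma}\label{lem:window}
Let $X$ be a bond that splits both holes. There are $a_1\in[0,p)$,
$a_2\in(a_1,a_1+p)$ and $-2q\le b_1<b_2\le4q$ such that the terminals of
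$X$ are the projections of the $s_i$ with $i\in(a_1,a_2]$ and the $t_j$
with $j\in(b_1,b_2]$, and
\[ c_f(X)\ge u_0(a_2,b_2)+v_0(a_1,b_1). \]
\end{lemma}

\begin{proof}
The dual cycle of $X$ consists of two disjoint paths across the annulus. A
lift of $X$ lies between lifts of these paths. It is thus the intersection
of a left set and a right set whose residual capacities sum to $c_f(X)$.
Choosing the lift with $a_1\in[0,p)$ gives everything except the bounds on
$b_1$ and $b_2$.

Adding the same multiple of $q$ to $b_1$ and $b_2$ changes neither the
projected terminals nor $\xi(a_2,b_2)-\xi(a_1,b_1)$. Normalize so that
$b_1\in[0,q)$, and hence $b_2<2q$. It suffices to show that
\[ \Lambda(a_2,b_2+wq)+\Lambda'(a_1,b_1+wq) \]
is minimized at some $w\in[-2,2]$. By~\eqref{eq:sandwich} and our choice
of numbering, its change from $w$ to $w+1$ is nonnegative for $w\ge2$ and
nonpositive for $w\le-3$.
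\end{proof}

Let $\mu_u$ and $\mu_v$ be the minima of $u_0$ and $v_0$ over
$[-p,2p]\times[-4q,4q]$. We define two grids on $(-p,2p]\times(-6q,6q]$.
Row $i$ and column $j$ stand for the projections of $s_i$ and $t_j$. The
quadrant prices are
\[
\begin{array}{ll}
\text{in the \emph{near} grid:} & u=u_0+\mu_v,\qquad v=v_0+\mu_u,\\[2pt]
\text{in the \emph{far} grid:} & u=v=\mu_u+\mu_v .
\end{array}
\]
The unknown $\theta$ cancels in all of these. In both grids, $S(A)$ is the
minimum of $\kappa_x(I)$ over the cyclic intervals $I\subseteq L$ that
contain the terminals of $A$. Likewise, $T(B)$ is the minimum of
$\kappa_x(L\cup J)$ over the cyclic intervals $J\subseteq R$ that avoid
the terminals of $B$. Call the rows $1,\dots,p$ \emph{active}.

\begin{lemma}\label{lem:two}
The near and far grids are priced grids. The paths of any residual flow
from $L$ to $R$ can be divided between the active rows of the two grids so
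that both loads are $1$-light. For a bond $X$, the pairs in active rows
that leave $X$ are covered by $O(1)$ boxes of price at most $c_f(X)$.
\end{lemma}

\begin{proof}
\emph{The conditions.} Only (P3) for the near grid needs an argument, and
by symmetry only for $u$. It suffices to prove it for $u_0$. Let $Y$ and
$Y'$ be regular left sets attaining $u_0(a,b)$ and $u_0(a',b')$. If the
priced box is a quadrant, let $Z$ be the corresponding minimum left or
right set. Then $c_f(Z)\le\omega$, and~\eqref{eq:uncross} applies in the
cover.

If the box is a strip, let $Z$ be the set in the cell that attains
$\omega$, and let $\widetilde Z$ be its full preimage. Since
$a'\le a+12p$ and $b'\le b+12q$, the set
\[ (\widetilde Z\cap Y'\cap\tau^{12}Y)\cup Y \]
is a left set of type $(a',b)$. A dart leaving it either leaves one of
$Y$, $Y'$ and $\tau^{12}Y$, or leaves $\widetilde Z$ from a node of
$\tau^{12}Y\setminus Y$. The last set contains exactly $12$ lifts of each
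node. Hence $u_0(a',b)\le2u_0(a,b)+u_0(a',b')+12\omega$.

\emph{Loads.} Lift each path once, so that it starts at some $s_i$ with
$1\le i\le p$, and let $t_j$ be its end. The lifted paths respect the
residual capacities of the cover. If $j\in(-6q,6q]$, put the path at
$(i,j)$ in the near grid. The quadrants of that grid then have loads at
most $u_0\le u$ and $v_0\le v$.

Put each other path in row $i$ of the far grid, in any column that stands
for its destination. Translated by $\tau^{-2}$, every path with $j>6q$
leaves the left set that attains $\mu_u$. Translated by $\tau^2$, every
path with $j\le-6q$ leaves the right set that attains $\mu_v$. So the far
grid has total load at most $\mu_u+\mu_v$. In both grids, the bounds on
strips follow from the corresponding cuts in the cell.

\emph{Bonds.} Suppose some pair leaves $X$. If $X$ avoids $R$ or contains
$L$, then $O(1)$ strips of price at most $c_f(X)$ cover the leaving pairs.
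Otherwise Lemma~\ref{lem:window} applies. It shows that the far price
$\mu_u+\mu_v$, and the near prices $u(a_2,b_2)$ and $v(a_1,b_1)$, are all
at most $c_f(X)$. The whole far grid is one quadrant.

In the near grid, let $(i,j)$ be a leaving pair in an active row. Then
$i\in(a_1+wp,a_2+wp]$ for some $w\in\{0,-1\}$, and
$j\notin(b_1+wq,b_2+wq]$. So the pair lies in the $u$-quadrant at
$(a_2+wp,b_2+wq)$ or in the $v$-quadrant at $(a_1+wp,b_1+wq)$. The prices
of these quadrants do not depend on $w$.
\end{proof}

\subsection{Computing the Prices}

\begin{lemma}\label{lem:pre}
After $O(N\log N)$ preprocessing, the following are available in
$O(\log N)$ time each:
\begin{enumerate}
\item[(i)] $\kappa(I)$ for a cyclic interval $I$ of a hole, and
$\kappa(I\cup R)$ if there is another hole $R$;
\item[(ii)] $\Lambda(a,b)$ and $\Lambda'(a,b)$ for
$(a,b)\in[-p,2p]\times[-6q,6q]$.
\end{enumerate}
\end{lemma}

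\begin{proof}
(i) Let $I$ be a nonempty proper interval of the hole $L$. Consider the
sets $X$ with $X\cap L=I$, with no condition on the other hole. Both $I$
and $L\setminus I$ are connected, so some set of minimum capacity is a
bond. Its capacity is the dual distance between the two gaps at the ends
of $I$, where the other hole counts as an ordinary face. So~\cite{Kle}
supplies these minima. This settles the case of one hole.

With two holes, compute a maximum flow from $L$ to $R$, and apply the
previous paragraph to its residual network. There the source side $Z$ of a
minimum cut has capacity zero. Replacing $X$ by $X\cap Z$ excludes $R$ at
no cost. So the minimum is $\kappa(I)$ minus the outflow of $I$, which is
known from prefix sums. Similarly, a maximum flow from $R$ to $L$, and the
union with the source side of its cut, give $\kappa(I\cup R)$. The values
of the two flows are $\kappa(L)$ and $\kappa(R)$.

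(ii) By duality, $\Lambda(a,b)$ is the distance in the lifted dual between
the gap after $s_a$ and the gap after $t_b$. Likewise $\Lambda'(a,b)$ is
the distance in the opposite direction. We describe the computation for
$\Lambda$, taking its paths to start on $L$. The computation for
$\Lambda'$ is symmetric.

First we show that
\begin{equation}\label{eq:slope}
-\kappa(L)\le\Delta\le\kappa(R).
\end{equation}
Take a regular left set of type $(a,b)$, and add to it the next lift of
each node of a set attaining $\kappa(R)$. The type becomes $(a,b+q)$, and
the capacity grows by at most $\kappa(R)$. For the other inequality,
remove the last lift of each node outside a set attaining $\kappa(L)$.

Place a node in each hole and join it to the terminals by edges of
unlimited capacity. The gaps are now faces. Start from a maximum flow from
$L$ to $R$ and run Erickson's algorithm in the opposite direction, rooted
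at gap $0$ of $L$. The net flow $\lambda$ from $L$ to $R$ falls from
$\kappa(L)$ to $-\kappa(R)$.

At each moment, the tree path to gap $0$ of $R$ lifts to a shortest path
of some type $(0,wq)$, where $w$ minimizes $\Lambda(0,wq)+\lambda w$. A
dynamic tree reports $w$ and $\Lambda(0,wq)$ after each exchange. An
exchange alters the path by a simple cycle, so it changes $w$ by at most
one. We thus learn $\Lambda(0,wq)$ for every $w$ between the first value
$w_1$ and the last value $w_2$.

By the optimality of $w_1$ and $w_2$, convexity, and~\eqref{eq:slope}, we
have $\Delta(0,wq)=-\kappa(L)$ for $w<w_1$ and $\Delta(0,wq)=\kappa(R)$
for $w\ge w_2$. So $\Lambda(0,wq)$ is known for all $w$. After doing the
same for $\Lambda'$, we can fix the numbering required in
Section~\ref{sec:two}.

In that numbering, let $w_0$ be the integer between $w_1$ and $w_2$ that
is nearest to $0$. Rerun the algorithm to extract the lifted path $\pi$ of
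type $(0,w_0q)$. Its projection is simple. So its translates are disjoint,
and the part of the lifted dual from $\tau^{-10}\pi$ to $\tau^{10}\pi$ has
size $O(N)$.

Let $Y^-\subseteq Y^+$ be the left sets bounded by these two translates.
Each is minimum for its type. If $Y$ is a minimum left set of an
intermediate type, then so is $(Y\cap Y^+)\cup Y^-$, by submodularity.
Hence this part of the dual contains a shortest path of every intermediate
type. Its gaps lie on its outer face. So~\cite{Kle} supplies
$\Lambda(a,b)$ for $|a|\le10p$ and $|b-w_0q|\le10q$.

If $w_0=0$ we are done. Otherwise let $a\in[-p,2p]$. If $w_0<0$, the
monotonicity of $\Delta$ gives $\Delta(a,b)=\kappa(R)$ for
$b\ge(w_0+2)q$. If $w_0>0$, it gives $\Delta(a,b)=-\kappa(L)$ for
$b\le(w_0-2)q$. In either case each remaining value is a computed value
plus a known multiple of $\kappa(R)$ or $\kappa(L)$.
\end{proof}

\begin{lemma}\label{lem:prices}
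Given $x$, after $\Ot(k)$ further time, each query required by
Lemma~\ref{lem:gadget} can be answered in $\Ot(1)$ time, for all the grids
above. All prices are $O(W)$.
\end{lemma}

\begin{proof}
Prefix sums of $x$ and Lemma~\ref{lem:pre} give the required values of
$\kappa_x$, $u_0+\theta$ and $v_0-\theta$. Submatrix minima of the last
two matrices~\cite{KMNS} then give the quadrant prices of the near and far
grids, and their submatrix minima.

With one hole, $\varphi=\kappa_x$. With two holes, let $I$ be a nonempty
proper cyclic interval $(a_1,a_2]$ of $L$, with $a_1\in[0,p)$. We claim
that
\[
\varphi(I)=\min\Bigl\{\kappa_x(I),\ \ \kappa_x(I\cup R),\ \
\min_{|b|\le4q}u_0(a_2,b)+\min_{|b|\le4q}v_0(a_1,b)\Bigr\}.
\]
The value $\varphi(I)$ is attained by a bond, so Lemma~\ref{lem:window}
gives ``$\ge$''. For ``$\le$'', only the third term needs an argument.
Project the intersection of the two minimizing sets to the cell. The
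projection meets $L$ in $I$, and each dart leaving it has a lift that
leaves one of the two sets. This proves the claim. Again $\theta$ cancels,
so $\varphi(I)$ can be evaluated in $\Ot(1)$ time. On the empty and full
intervals, $\varphi$ is zero.

Each remaining query minimizes a submodular function over a family of
cyclic intervals $(a,a']$ of one hole. The family is given by $O(1)$ pairs
of ranges for $a$ and $a'$. Index these intervals by $a$ and $a'$, going
around the hole a constant number of times. With the order of $a'$
reversed, the values form a partial Monge matrix. So~\cite{KMNS} applies.

Cuts in the cell have residual capacity at most $W$. A simple dual path
across the annulus, taken in both directions, shows that
$u_0(0,0)+v_0(0,0)\le W$. Changing a type by $O(1)$ periods changes $u_0$
and $v_0$ by $O(W)$. This bounds all prices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
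Let $H_x$ be the union of the gadgets of all the grids. Join each terminal
to the inputs that stand for it, using only the active rows in the near
and far grids. Join each output to its terminal. Give these joining arcs a
capacity larger than the total capacity of the gadgets. The grids have
$O(k\log k)$ rows and columns altogether. So Lemmas~\ref{lem:gadget},
\ref{lem:pre} and~\ref{lem:prices} give the time bounds.

(a) Route $y$ in the residual network of $f$. Decompose the routing into
paths between distinct terminals, discarding cycles. A path with both ends
on one hole belongs to a grid of the lowest common ancestor of its ends.
Any other path belongs to a near or far grid. By Lemmas~\ref{lem:one}
and~\ref{lem:two}, all the loads are $1$-light. By
Lemma~\ref{lem:gadget}(a), $H_x$ routes $y$.

(b) Decompose a routing of $y$ in $H_x$ into paths within each gadget. For
a bond $X$ of the cell, $y(X)$ is at most the total load on the pairs that
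leave $X$. By Lemmas~\ref{lem:one} and~\ref{lem:two}, these pairs are
covered by $O(\log k)$ boxes of price at most $c_f(X)$. By
Lemma~\ref{lem:gadget}(b), $y(X)\le\alpha\,c_f(X)$ with $\alpha=\Ot(1)$.
Lemma~\ref{lem:bond} now shows that $x+y/\alpha$ is routable.
\end{proof}

\section{Converting a maximum pseudoflow into a maximum flow}
\label{sec:convert}

This step is known~\cite{Hoc,BKMNW}. We give the short argument in our
notation.

\begin{lemma}\label{lem:convert}
In a planar graph, a maximum pseudoflow can be converted into a maximum
flow in linear time.
\end{lemma}

\begin{proof}
Let $X$ be the set reachable from the excesses by residual paths. Then
$\out_f\le\sigma$ on $X$ and $\out_f\ge\sigma$ outside $X$. Every dart
leaving $X$ is saturated, so no positive flow enters $X$. Make $f$ acyclic
in linear time by the method of Kaplan and Nussbaum~\cite{KN}. This
preserves all outflows, and hence these properties.

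Scan $X$ in reverse topological order. Whenever
$\out_f(z)<\min\{\sigma(z),0\}$, reduce the flow entering $z$ until
equality holds. This only lowers the outflows of nodes of $X$ that are
scanned later.

Next scan the complement of $X$ in topological order. Whenever
$\out_f(z)>\max\{\sigma(z),0\}$, reduce the flow leaving $z$ until
equality holds. This only raises the outflows of nodes outside $X$ that
are scanned later.

The result is a flow. It saturates the sinks in $X$, the sources outside
$X$, and the darts leaving $X$. It is therefore maximum.
\end{proof}

\end{document}
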